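\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\bI}{\mathbb I}
\newcommand{\bT}{\mathbb T}
\newcommand{\bG}{\mathbb G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\dif}{\mathsf d_h}
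\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Weak solutions to compressible non-Newtonian viscous models\\ in the range $q>2d/(d+2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Navier--Stokes system for a compressible non-Newtonian fluid has global weak solutions for all data of finite energy. The viscous stress lies in the subdifferential of a convex potential of growth $q$, and the pressure is $\vr^\gamma$. Every $q>2d/(d+2)$ is admissible, as in the theory of homogeneous incompressible fluids, provided $\gamma>\max\{\frac q{q-1},\frac{dq}{(d+2)q-2d}\}$. The solutions carry no Reynolds stress, and the rheological law holds almost everywhere, including in the vacuum.
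\end{abstract}

\section{Introduction}
We consider the system
\begin{subequations}\label{sys}
\begin{align}
\partial_t\vr+\Div(\vr u)&=0,\label{ce}\\
\partial_t(\vr u)+\Div(\vr u\otimes u)+\nabla\vr^\gamma&=\Div\bS,\label{me}\\
\bS:\bD u&=F(\bD u)+F^*(\bS)\label{law}
\end{align}
\end{subequations}
in $Q=(0,T)\times\Omega$, where $\Omega\subset\R^d$, $d\ge2$, is a bounded Lipschitz domain. Here $\vr$ is the density, $u$ the velocity, $\bD u$ its symmetric gradient and $\bS$ the viscous stress. The potential $F$ is convex and has growth $q$, and $F^*$ is its conjugate. Thus \eqref{law} says that $\bS\in\partial F(\bD u)$. The basic example is the power-law fluid, which is shear-thinning when $q<2$.

For homogeneous incompressible fluids, weak solutions were constructed by Wolf \cite{Wo} for $q>(2d+2)/(d+2)$, and by Diening, R\r{u}\v{z}i\v{c}ka and Wolf \cite{DRW} for $q>2d/(d+2)$. The latter is the range in which the convective term is compact. For compressible Newtonian fluids, the theory of Lions \cite{PLL} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} relies on the effective viscous flux, which requires a linear isotropic stress. Bresch and Jabin \cite{BJ} allowed a small anisotropy.

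Much less is known when the fluid is both compressible and non-Newtonian. Mamontov \cite{Ma} treated potentials of exponential growth. Feireisl, Liao and M\'alek \cite{FLM} treated laws that force $\Div u$ to be bounded. The argument of Zhikov and Pastukhova \cite{ZP} for power laws has a gap, see \cite{FLM,BS}. Burtea and Szlenk \cite{BS} solved the steady problem for $q>3d/(d+2)$ and suitable $\gamma$, and list the unsteady problem as open. For one space dimension see \cite{BBS,LYZ}. In several dimensions, Abbatiello, Feireisl and Novotn\'y \cite{AFN} introduced dissipative solutions. For these, the momentum equation contains a measure-valued Reynolds stress and \eqref{law} is replaced by an energy inequality. Abbatiello and Donatelli \cite{AD} constructed dissipative solutions for the free boundary model of Lions and Masmoudi \cite{LM}. They point out that weak solutions are not known for compressible power-law fluids.

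Our purpose is to solve this existence problem for \eqref{sys}, in the whole range of $q$ of \cite{DRW}. The Lipschitz truncation used there is not available, because the equations control $\partial_t(\vr u)$ and not $\partial_tu$ (compare \cite{AB}). Pointwise truncations of $u$, as in \cite{BM,Wo}, are compatible with any density. However, they produce the product $\vr^\gamma\nabla u$, while the pressure is only slightly better than integrable. We overcome this in three steps.
\begin{itemize}
\item We show that the pressure is bounded in $L^{q'}$ on the set where the velocity is bounded, after removing a set of small capacity. The proof is a downward induction on the size of the pressure.
\item The work of the pressure may still concentrate, and it has no sign. We construct an approximate solution of $\Div\nabla F(\bD z)=\nabla(\text{high part of the pressure})$ with a small material derivative. When $u-z$ is used in place of $u$, convexity gives the concentrations a sign.
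\item We compare the truncated energy balance with the limit velocity frozen at one instant. This gives a pointwise inequality between the viscous defect and the pressure defect.
\end{itemize}
Compactness of the density then follows by taking the power $1/\gamma$ of the weak limit of the pressure. This device is due to Zhikov and Pastukhova \cite{ZP} and to Bresch and Burtea \cite{BB}.

Section \ref{s2} contains the hypotheses and the main result. Section \ref{s3} introduces the approximations. Sections \ref{s4} and \ref{s5} carry out the first two steps above. In Section \ref{s6} we pass to the limit.

\section{Formulation of the problem and main result}\label{s2}
\subsection{Viscous stress}
Write $\bD_0=\bD-\frac1d(\tr\bD)\bI$. We assume that $F:\R^{d\times d}_{\rm sym}\to[0,\infty)$ is convex, $F(0)=0$, and
\begin{equation}\label{F}
\mu|\bD_0|^q-C\le F(\bD)\le C(1+|\bD|^q)\qquad\text{for some }\mu>0,\ q>1 .
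\end{equation}
Then $|\bS|\le C(1+|\bD|^{q-1})$ for $\bS\in\partial F(\bD)$. We do not require isotropy, smoothness, strict convexity or a bulk viscosity. Examples are the power-law and Herschel--Bulkley potentials $\tau_*|\bD_0|+\mu|\bD_0|^q+\mu'|\tr\bD|^q$ with $\tau_*,\mu'\ge0$, and all positive definite quadratic forms.

\subsection{Initial and boundary data}
We impose $u=0$ on $\partial\Omega$ and $(\vr,\vr u)(0)=(\vr_0,\mathbf m_0)$. We assume that $\vr_0\ge0$, that $\mathbf m_0=0$ on $\{\vr_0=0\}$, and that
\begin{equation}\label{data}
\mathcal E(\vr_0,\mathbf m_0)<\infty,\qquad
\mathcal E(\vr,\mathbf m):=\int_\Omega\Big(\frac{|\mathbf m|^2}{2\vr}+\frac{\vr^\gamma}{\gamma-1}\Big)dx .
\end{equation}

\subsection{Definition of weak solutions}
Primes on exponents denote conjugates, and $a=2\gamma/(\gamma+1)$. Functions on $\Omega$ are extended by zero.

\begin{Definition}\label{def}
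A triple $(\vr,u,\bS)$ is a finite energy weak solution of \eqref{sys} if the following hold.
\begin{enumerate}
\item[(i)] $0\le\vr\in C_{\rm w}([0,T];L^\gamma)$, $u\in L^q(0,T;W^{1,q}_0)$, $\vr u\in C_{\rm w}([0,T];L^a)$ and $\bS\in L^{q'}(Q)$. The initial data are attained.
\item[(ii)] Equation \eqref{ce} holds in $\cD'((0,T)\times\R^d)$, also in the renormalized sense.
\item[(iii)] Equation \eqref{me} holds in $\cD'(Q)$, and \eqref{law} holds a.e.\ in $Q$.
\item[(iv)] $\mathcal E(\vr,\vr u)(\tau)+\int_0^\tau\!\int_\Omega\bS:\bD u\le\mathcal E(\vr_0,\mathbf m_0)$ for all $\tau\in[0,T]$.
\end{enumerate}
\end{Definition}

\subsection{Main result}
\begin{Theorem}\label{main}
Assume \eqref{F}, \eqref{data} and
\begin{equation}\label{exp}
q>\frac{2d}{d+2},\qquad \gamma>\max\Big\{\frac q{q-1},\ \frac{dq}{(d+2)q-2d}\Big\}.
\end{equation}
Then, for every $T>0$, system \eqref{sys} has a finite energy weak solution.
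\end{Theorem}

\begin{Remark}
The second bound on $\gamma$ says exactly that $W^{1,q}_0$ embeds compactly in $L^{a'}$, which is the usual condition for compactness of the convective term. It implies the first bound when $q\le d/2$. In two dimensions the theorem covers all $q>1$ and $\gamma>q'$. In three dimensions it covers $\gamma>3q/(5q-6)$ for $6/5<q\le3/2$, and $\gamma>q'$ for $q\ge3/2$. We do not claim that these bounds on $\gamma$ are optimal. Our constants depend on $\gamma$, and we treat neither the limit $\gamma\to\infty$ nor the inflow conditions of \cite{AD}.
\end{Remark}

\section{The approximating problem}\label{s3}
By \eqref{exp} we can fix an integer $N>\max\{d,q\}$ such that, with $\frac1r=\frac1q+\frac1N$,
\begin{equation}\label{N}
\frac1\gamma+\frac1r+\frac1N<1,\qquad \max\Big\{\frac1r-\frac1d,\frac1N\Big\}<\frac1{a'} .
\end{equation}
Unless a domain is shown, integrals and norms $\|\cdot\|_p$ are over $(0,T)\times\R^d$. For a weight $\om$ we write $\|f\|_{p,\om}^p=\int\om|f|^p$ and $\om(\mathcal A)=\int_{\mathcal A}\om$. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$.

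\subsection{The scheme}
Let $[f]=j_\ep*f$ be a spatial mollification. We take the kernel of the form $j=j_0^N$, with $0\le j_0\in C_c^\infty(B_1)$ radial. Let $\iota\in C_c^\infty(\Omega;[0,1])$ vanish where $\dist(x,\partial\Omega)\le2\ep$, equal $1$ where $\dist(x,\partial\Omega)\ge4\ep$, and satisfy $|\nabla\iota|\le C/\ep$. For $k\ge1$ consider
\begin{equation}\label{app}
\begin{gathered}
v=[\iota u],\qquad D_t=\partial_t+v\cdot\nabla,\\
\partial_t\vr+\Div(\vr v)=-\sigma\vr,\qquad 0<\vr\le k,\qquad \sigma=1_{\{\vr=k\}}\max\{-\Div v,0\},\\
\vr D_tu+\iota\nabla[\vr^\gamma]=\Div\bS,\qquad \bS\in\partial F(\bD u).
\end{gathered}
\end{equation}
The velocity and the pressure are mollified in a similar way in \cite{BB,BS}. Put $\bT=\bS-[\vr^\gamma]\bI$. Call a function of $(t,x)$ \emph{admissible} if it is bounded and its first derivatives lie in $L^p_{\rm loc}$ for all $p<\infty$.

\begin{Lemma}
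For data smooth on $\overline\Omega$ with $0<\vr_0\le k$, problem \eqref{app} has a solution with $\vr$ Lipschitz in $Q$ and $u\in C([0,T];L^2)\cap L^q(0,T;W_0^{1,q})$. It satisfies
\begin{equation}\label{en}
\frac d{dt}\mathcal E(\vr,\vr u)+\int_\Omega\bS:\bD u+\int_\Omega\sigma\Big(\frac12\vr|u|^2+\frac{\gamma\vr^\gamma}{\gamma-1}\Big)=0 .
\end{equation}
Let $\psi,y$ be admissible, with $\psi$ compactly supported in $(0,T)\times\{\iota=1\}$. Let $e(u,y)$ be smooth, with $\partial_ue$ and its first derivatives bounded for bounded $y$. Then
\begin{equation}\label{chain}
\int\bT:\nabla\big(\psi\,\partial_ue(u,y)\big)=\int\vr\,\big(e\,(D_t\psi-\sigma\psi)+\psi\,\partial_ye\cdot D_ty\big).
\end{equation}
\end{Lemma}

\begin{proof}
Let $v\in L^\infty(0,T;W^{3,\infty})$ be given and supported in $\{x\in\Omega:\dist(x,\partial\Omega)\ge\ep\}$. Its flow $X$ preserves $\Omega$. The density is
\[
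\log\vr(t,X)=l(t)-\sup_{s\le t}\,(l(s)-\log k)_+,\qquad l(t)=\log\vr_0-\int_0^t\Div v(s,X)\,ds .
\]
It is Lipschitz, and bounded below in terms of $\|v\|_{L^1W^{1,\infty}}$.

For $U=u\circ X$ the momentum equation is a monotone parabolic inclusion without convective term. The coefficient of $\partial_tU$ is positive and Lipschitz. The operator is coercive by Korn's inequality $\|\nabla u\|_{L^q}\le C\|\bD_0u\|_{L^q}$, valid in $W^{1,q}(\R^d)$. Since $W^{1,q}_0\subset L^2$, monotone operator theory \cite{JLL} gives a unique solution, with $\partial_tU\in L^{q'}(0,T;W^{-1,q'})$. Smooth functions are dense in this class. Hence the chain rule applies, and gives \eqref{chain} and the balance of kinetic energy.

As $\vr\le k$, this balance bounds $u$ in $L^qW^{1,q}$ and $\sqrt\vr u$ in $L^\infty L^2$, independently of $v$. So $v\mapsto[\iota u]$ takes values in a fixed ball of $L^1W^{3,\infty}$. On this ball $\vr$ is uniformly positive, so the values are also bounded in $L^\infty W^{3,\infty}$. On the resulting convex set, with the topology of $L^1C^2$, the map is compact by the Aubin--Lions lemma. It is continuous by Minty's argument and uniqueness. Schauder's theorem gives a fixed point. For it, $\int_\Omega\iota u\cdot\nabla[\vr^\gamma]=-\int_\Omega\vr^\gamma\Div v$, which yields \eqref{en}.
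\end{proof}

From \eqref{en} and the inequalities of Korn and Hardy we get, uniformly in $\ep$ and $k$,
\begin{equation}\label{unif}
\begin{gathered}
\|\vr\|_{L^\infty L^\gamma}+\|\vr u\|_{L^\infty L^a}+\|\nabla u\|_q+\|\nabla(\iota u)\|_q+\|\bS\|_{q'}\le C,\\
\|v-u\|_q\le C\ep,\qquad \|\sigma\vr|u|^2\|_1\le C,\qquad \|\sigma\vr\|_1\le Ck^{1-\gamma}.
\end{gathered}
\end{equation}

\subsection{Operators and the material derivative}
For $R>0$ define the spatial operators
\[
H_R=(1-R^2\Delta)^{-1},\qquad J_R=R(1-R^2\Delta)^{-1/2},\qquad \cR_R=\nabla J_R .
\]
The kernels of $H_R$, $R\nabla H_R$ and $J_R/R$ are $L^1$-dilations by $R$ of integrable, exponentially decaying functions. That of $H_R$ is a probability density. The components of $\cR_R$ are skew-symmetric Calder\'on--Zygmund operators, uniformly in $R$, with kernels bounded by $C|x|^{-d}e^{-|x|/2R}$. We shall use
\begin{equation}\label{ops}
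\begin{gathered}
I-H_R=-\cR_R\cdot\cR_R,\qquad \nabla H_R=R^{-2}J_R\cR_R,\qquad H_{R/2}-H_R=\tfrac34H_{R/2}(I-H_R),\\
\|[\cR_R,b]f\|_q\le CR\|\nabla b\|_q\|f\|_\infty .
\end{gathered}
\end{equation}
Regularity along the flow will be measured by
\[
\tn f=\|f\|_N+\|D_tf\|_r .
\]
If $\phi$ is Lipschitz and $\phi(0)=0$, then $\tn{\phi(f)}\le\operatorname{Lip}(\phi)\tn f$.

\begin{Lemma}\label{slow}
The operators $H_R$, $J_R/R$ and $\cR_R$ are bounded for $\tn\cdot$, uniformly in $R,\ep,k$.
\end{Lemma}

\begin{proof}
It suffices to show $\|[v\cdot\nabla,\mathcal T]f\|_r\le C\|\nabla v\|_q\|f\|_N$ for each of these operators $\mathcal T$. For the first two, the kernel $\mathsf k$ satisfies $\int_{\R^d}|x||\nabla\mathsf k|\le C$, and this is the commutator estimate of \cite{DL}. For the third, write $[v\cdot\nabla,\cR_i]f=\cR_i(f\Div v)-\sum_j[\partial_jJ\partial_i,v_j]f$ and
\[
[\partial_jJ\partial_i,b]f=(\partial_jb)\cR_if+\cR_j(f\partial_ib)-\cR_j[J^{-1},b]\cR_if .
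\]
Now use the estimate $\|[(1-\Delta)^{1/2},b]f\|_{L^r}\le C\|\nabla b\|_{L^q}\|f\|_{L^N}$ of \cite[Theorem 1.9]{Li}, rescaled by $R$.
\end{proof}

\subsection{Integrability of the pressure}
Fix $\varphi=\varphi_0^N$ with $\varphi_0\in C_c^\infty(Q;[0,1])$. Take $\ep$ so small that $\iota=1$ near its support, and set
\[
\pi=\varphi[\vr^\gamma].
\]
Constants may depend on $\varphi$ and on the initial energy, but never on $\ep$ or $k$.

\begin{Lemma}\label{pres}
We have $|D_t\pi|\le\pi^{1-1/N}\mathfrak g$ with $\|\mathfrak g\|_r\le C$. Moreover $\|\pi\|_{1+1/N}\le C$.
\end{Lemma}

\begin{proof}
The function $p=\vr^\gamma$ solves $\partial_tp+\Div(pv)=-((\gamma-1)\Div v+\gamma\sigma)p$. Therefore
\[
|D_t[p]|(x)\le C\sup_{B_\ep(x)}|\nabla v|\ \big((j_\ep+\ep|\nabla j_\ep|)*p\big)(x).
\]
The supremum is bounded by a multiple of the maximal function of $\nabla(\iota u)$. Since $|\nabla j|\le Cj^{1-1/N}$, the last factor is at most $C[p]^{1-1/N}\tilde p^{1/N}$, where $\tilde p$ is the mean of $p$ on $B_\ep(x)$. Also $|D_t\varphi|\le C\varphi^{1-1/N}(1+|v|)$. This proves the first claim.

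Let $\beta=(1+\pi)^{1/N}-1$. It is bounded in $L^\infty L^N$, and $|D_t\beta|\le\mathfrak g$. The field $\xi=-\nabla H_1\beta$ has divergence $\beta-H_1\beta$. Both $\xi$ and $H_1\beta$ are bounded, and $\nabla\xi$ is bounded in $L^\infty L^N$. By \eqref{N} and Sobolev's embedding,
\[
D_t\xi=-\nabla H_1(D_t\beta+\beta\Div v)+\nabla H_1\Div(\beta v)+v\cdot\nabla\xi
\]
is bounded in $L^1(0,T;L^{a'}(\Omega))$. So \eqref{chain} with $e=u\cdot\xi$ and $\psi=\varphi$ gives $\int\pi\beta\le C$.
\end{proof}

\section{Decomposition of the pressure}\label{s4}
\subsection{Weights and cut-off functions}
Let $\ka=1/(12N)$. A \emph{level} is an element of $\{4,4^2,\dots\}$. The letter $\ell$ stands for a quantity $C(\log\La)^C$, where $\La$ is the level under discussion. For $\La\ge1$ put
\[
K=\La^{3\ka},\qquad \om=\om_\La=\Big(1+\frac{|u|^2}{K^2}\Big)^{-\frac12(1-\frac1N)},\qquad\Theta(u)=\om u,\qquad A=\partial_u\Theta .
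\]
The weight increases with $\La$, and $\om\ge\frac12$ where $|u|\le K$. The matrix $A$ is symmetric, with $\om\bI/N\le A\le\om\bI$ and $|\partial_uA|+|\partial_u\om|\le C\om/(K+|u|)$. At each time,
\begin{equation}\label{w1}
|A(x)-A(y)|\le C\om(x)\frac{|u(x)-u(y)|}K,\qquad \om(x)\le C\om(y)+\frac{|u(x)-u(y)|^q}{K^q}.
\end{equation}
The first bound follows from the mean value theorem if $2|u(x)-u(y)|\le K+|u(x)|$; otherwise its right side is bounded below. For the second, distinguish whether $|u(x)-u(y)|\le K$. The second bound and Jensen's inequality give, for $1\le p<\infty$,
\begin{equation}\label{w2}
\|\mathcal Tf\|_{p,\om}^p\le C\|f\|^p_{p,\om}+C\|f\|_\infty^p(R/K)^q,
\end{equation}
where $\mathcal T$ is $H_R$, $R\nabla H_R$, $J_R/R$, or a translation of length $R$.

For a level $\La$ set
\begin{gather*}
P=P_\La=\min\{\pi,\La\},\qquad W_R=P-H_RP,\qquad R_*=\La^{1-q'+\ka},\\
\cW(R,\la)=\la^{-q'}+(R\La^{1-\ka}/\la)^q .
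\end{gather*}
If $q\neq2$, the two terms of $\cW$ are equal at $\la=\La(R/R_*)^{q/(q-q')}$. Let $\tau_R$ be $c_1$ times this value, with $c_1>0$ small. If $q=2$, let $\tau_R=0$. Let $\widehat W_R$ be the truncation of $W_R$ to $[-\tau_R,\tau_R]$. We split $W_R=W_R^f+W_R^g$ by the rule
\[
\begin{array}{c|cc}
& R\le R_*&R>R_*\\\hline
q\le2& W^f_R=0&W_R^g=\widehat W_R\\
q>2& W_R^f=\widehat W_R&W_R^g=0 .
\end{array}
\]
Thus, up to constants, $W^g_R$ collects the amplitudes $\la\le\La$ at which the first term of $\cW$ dominates, and $W_R^f$ collects the others. Let $R$ run through $2^{\mathbb Z}R_*\cap[\La^{-q'},1]$, a set with extreme elements $R_-<R_+$. By \eqref{ops} we have $P_\La=f_\La+g_\La$, where
\[
f_\La=H_{R_+}P+\tfrac34\sum_RH_{R/2}W_R^f,\qquad g_\La=W_{R_-/2}+\tfrac34\sum_RH_{R/2}W^g_R .
\]
The thresholds $\tau_R$ that are used form a geometric series, so we can fix $c_1$ such that
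\begin{equation}\label{close}
|f_\La-H_{R_*}P|\le\La/32 .
\end{equation}
Define $\chi_\La=\chi(f_\La/\La)$ and $\cN_\La=\{|g_\La|\ge\La/16\}$. For a level $L$ define
\[
\zeta_L=\prod_{\La\ge L}\chi_\La,\qquad \Gamma_L=\sum_{\La\ge L}\La1_{\cN_\La},\qquad \mathcal G_L=\bigcap_{\La\ge L}\{f_\La\le\La/2\}.
\]
If $\La\ge64\sup\pi$, then $\chi_\La\equiv1$ and $\cN_\La=\emptyset$. The set $\mathcal G_L$ contains the support of $\zeta_L$. If $\La\le\pi<4\La$ and $f_\La\le\La/2$, then $g_\La\ge\La/2$. Hence
\begin{equation}\label{piG}
\pi\le L+4\Gamma_L\quad\text{on }\mathcal G_L .
\end{equation}
Lemmas \ref{slow} and \ref{pres} give
\begin{equation}\label{tn}
\tn{P_\La}+\tn{f_\La}\le\ell\La^{1-1/N},\qquad \tn{1-\zeta_\La}\le\ell\La^{-1/N}.
\end{equation}

Finally let $s=(1+q')/2$, $m=q+q'$, and
\[
\cS(\la)=\int_Q\min\{|\bS/\la|^m,|\bS/\la|^s\}.
\]
Since $s<q'<m$, the quantities $\sup_\la\la^{q'}\cS(\la)$, $\sum_\La\La^{q'}\cS(\La)$ and $\int_0^\infty\la^{q'-1}\cS\,d\la$ are bounded by $C\|\bS\|_{q'}^{q'}$. We write $\dif f(t,x)=f(t,x+h)-f(t,x)$.

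\begin{Proposition}\label{cut}
There are $C_0$ and $\La_*$ such that, for every level $\La\ge\La_*$,
\begin{equation}\label{D}
\om_\La\{|\dif P_\La|>\la\}\le C_0\cS(\la)+\La^{-\ka^2/2}\,\cW(|h|,\la)\qquad(h\in\R^d,\ 0<\la\le\La).
\end{equation}
Moreover, with $c_\La=C(\La^{q'}\cS(\La)+\La^{-\ka^2/2})$, so that $\sum c_\La\le C$,
\begin{equation}\label{H}
\|\nabla\chi_\La\|_{q,\om_\La}\le C\La^{-\ka}\log^2\La,\quad
\|g_\La1_{\{\chi_\La<1\}}\|_{q',\om_\La}\le C\log^2\La,\quad
\om_\La(\cN_\La)\le c_\La\La^{-q'} .
\end{equation}
\end{Proposition}

The bounds \eqref{H} are trivial for $\La\ge64\sup\pi$. We argue by downward induction. We first show that \eqref{D} implies \eqref{H} at the same level, with constants determined by $C_0$. We then show that \eqref{H} at all higher levels implies \eqref{D}.

\subsection{From the increments to the cut-off functions}
Assume \eqref{D}. By Jensen's inequality, $(|W_R|-\la/2)_+$ is at most the average of $(|\dif P|-\la/2)_+$ against the kernel of $H_R$. Integrate against $\om$, and note that $\la^s\cS(\la)$ is nonincreasing. This gives
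\begin{equation}\label{W}
\om\{|W_R|>\la\}\le C\cS(\la)+C\La^{-\ka^2/2}\cW(R,\la)\le C\cW(R,\la).
\end{equation}
By \eqref{close}, $\cN_\La\subset\{|W_{R_*}|\ge\La/32\}$. Since $\cW(R_*,\La)=2\La^{-q'}$, the third bound in \eqref{H} follows.

Next integrate \eqref{W} over $\La^{-(q')^2}\le\la\le\La$. For smaller $\la$, use $\|W_R\|_1\le C$. By the choice of the splitting,
\[
\|W_R^g\|^{q'}_{q',\om}\le C\log\La,\qquad \|W_R^f\|_{q,\om}^q\le C(R\La^{1-\ka})^q\log\La .
\]
The first bound also holds for $W_{R_-/2}$, because $\cW(R_-,\la)\le C\la^{-q'}$ for $1\le\la\le\La$. We now apply \eqref{w2}. Its error terms are harmless, since $\La/K\le\La^{1-\ka}$ and
\[
\|W^g_R\|_\infty^{q'}(R/K)^q\le C(\La^\ka/K)^q\le C .
\]
Finally, $\|\nabla H_{R_+}P\|_q\le C\La^{1-1/q}$. Summing over the $O(\log\La)$ scales gives $\|\nabla f_\La\|_{q,\om}\le C\La^{1-\ka}\log^2\La$ and $\|g_\La\|_{q',\om}\le C\log^2\La$. This proves \eqref{H}.

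\subsection{The momentum equation with a bounded pressure}
Fix a large level $\La$, and assume \eqref{H} at all higher levels. Let $L$ be the least level with $L\ge\La^{1+\ka}$. Write $\zeta=\zeta_L$, $\Gamma=\Gamma_L$ and $\om=\om_\La$. Then
\begin{equation}\label{Gam}
\|\Gamma\|_{q',\om}\le C,\qquad\|\Gamma\|_{s,\om}^s\le CL^{s-q'},\qquad\om\{\Gamma>0\}\le CL^{-q'}.
\end{equation}
The term $\pi\nabla\zeta$ is not small, but it is almost a gradient. To see this, define
\[
y_L=-\int_0^{f_L}\frac\tau L\chi'\Big(\frac\tau L\Big)d\tau,\qquad \Pi=\zeta P_L+y_L,\qquad \cF_0=\pi\nabla\zeta+\nabla y_L=\pi\nabla\zeta-f_L\nabla\chi_L .
\]
We have $\frac L4(1-\chi_L)\le y_L\le\frac L2(1-\chi_L)$. Hence $0\le\Pi\le2L$, and \eqref{tn} gives $\tn\Pi\le\ell L^{1-1/N}$. We claim that
\begin{gather}
|\cF_0|\le C\big(|g_L|1_{\{\chi_L<1\}}+\Gamma\big)\sum_{\La'\ge L}|\nabla\chi_{\La'}|,\label{F0}\\
\min\{\Pi,\La\}=P_\La\quad\text{on }\{\Gamma=0\}.\label{same}
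\end{gather}

Suppose that $\Gamma=0$ and $f_L\le L/2$ at some point. There $\pi<9L/16$, so $f_{\La'}<\La'/4$ for all $\La'\ge4L$. Thus $\zeta=\chi_L$ and $\cF_0=g_L\nabla\chi_L$ at that point. Where $f_L>L/2$ we have $\zeta=\chi_L=0$ and $\cF_0=0$. Where $\Gamma>0$ we have $\Gamma\ge L$, and we use \eqref{piG}. This proves \eqref{F0}, and also shows that $\zeta=\chi_L$ on $\{\Gamma=0\}$. On this set, $\chi_L=1$ implies $\Pi=P_L$. If instead $\chi_L<1$, then $P_L>3L/16$, and so $\Pi\ge3L/16\ge\La$. This proves \eqref{same}.

Use \eqref{chain} with $e=\Theta(u)\cdot\xi$ and $\psi=\varphi\zeta$, for an admissible field $\xi$. After integrating $\nabla y_L$ by parts, we obtain
\begin{equation}\label{mod}
-\int\Pi\Div(A\xi)=-\int G:\nabla(A\xi)-\int(\cF+\zeta\bT\nabla\varphi)\cdot A\xi+\int\vr\,\Theta\cdot(D_t-\sigma)(\varphi\zeta\xi).
\end{equation}
Here $G=\zeta\varphi\bS-\zeta(\pi-P_L)\bI$ and $\cF=\varphi\bS\nabla\zeta-\cF_0$. By \eqref{piG}, \eqref{H}, \eqref{Gam} and \eqref{F0},
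\[
0\le\zeta(\pi-P_L)\le4\Gamma,\qquad\|G\|_{q',\om}\le C,\qquad\|\cF\|_{1,\om}\le\ell L^{-\ka}.
\]

\subsection{The estimate of the increments}
Let $R=|h|>0$ and $0<\la\le\La$, and omit the index $R$. Choose
\[
E=\cR\Pi,\qquad\phi=\frac E\la\min\Big\{\Big|\frac E\la\Big|^{m-2},\Big|\frac E\la\Big|^{-1}\Big\},\qquad\xi=J\phi .
\]
Thus $\phi$ is a Lipschitz function of $E/\la$, with $|\phi|\le1$, and $|\xi|\le CR$. Put
\[
B=\int\om\min\{|E/\la|^m,|E/\la|\}<\infty .
\]
Then $\|\phi\|^p_{p,\om}\le B$ for every $p\ge m'$, in particular for $p=q',m',s'$. We estimate the terms of \eqref{mod} in turn.

\emph{Pressure.} Since $\cR$ is skew-symmetric, the left side equals
\[
\int AE\cdot\phi+\sum_{i,j}\int\phi_j\,[\cR_i,A_{ij}]\Pi-\int\Pi\,\xi\cdot\Div A .
\]
The first term is at least $\la B/N$. Apply \eqref{w1} to the second term and \eqref{w2} to the third. Both are bounded in absolute value by $C(LR/K)(B+(R/K)^q)^{1/q'}$.

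\emph{Stress.} First, $\int|G||\nabla A||\xi|\le CR/K$. Split $G=G_m+G_s$, with $G_m=\zeta\varphi\bS1_{\{|\bS|\le\la\}}$. For $p=m,s$, commute $\om^{1/p'}$ with $\cR$ by means of \eqref{ops}:
\[
\int\om|G_p||\cR\phi|\le C\|G_p\|_{p,\om}B^{1/p'}+C\|\om^{1/p}G_p\|_{q'}R/K .
\]
The last norm is bounded, because $|G_m|\le|\bS|$ and $\om^{1/s}\le\om^{1/q'}$.

\emph{Forces.} We have $\int\om|\cF||\xi|\le\ell RL^{-\ka}$. Lemma \ref{pres}, with a larger cut-off function, bounds $\bT\nabla\varphi$ in $L^{1+1/N}$. So this term contributes at most
\[
C\|\xi\|_{N+1}\le CR\|\Pi\|_{N+1}/\la\le\ell RL^{1-1/(N+1)}/\la .
\]

\emph{Inertia.} Since $|\Theta|\le K(1+|u|)^{1/N}$, condition \eqref{N} gives $\|\vr\Theta\|_{r'}\le CK$. Both $D_t\varphi$ and $\sigma$ are bounded in $L^q$. By Lemma \ref{slow} and \eqref{tn}, the last term of \eqref{mod} is at most
\[
CK\big(\tn\xi+R\|D_t\zeta\|_r\big)\le\ell KRL^{1-1/N}/\la .
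\]

Divide by $\la$, and use Young's inequality and \eqref{Gam}:
\[
B\le C_1\cS(\la)+\ell\Big[\Big(\frac{LR}{K\la}\Big)^q+\frac{L^{s-q'}}{\la^s}+\frac R{K\la}+\frac{RL^{-\ka}}\la+\frac{KRL^{1-1/(N+1)}}{\la^2}\Big].
\]
The constant $C_1$ does not depend on the constants in \eqref{H}. We have $L/K\le4\La^{1-2\ka}$, $q'-s\ge\ka$ and $1/(N+1)\ge6\ka$. Hence the first two terms in the bracket are at most $C\La^{-\ka^2}\cW(R,\la)$. The last three are at most $C\La^{-\ka^2}R\La^{1-\ka}\la^{-2}$. By Young's inequality, $R\La^{1-\ka}\la^{-2}\le\cW(R,\la)$. Therefore
\begin{equation}\label{B}
B\le C_1\cS(\la)+\ell\La^{-\ka^2}\cW(R,\la).
\end{equation}

It remains to recover $\dif\Pi$ from $E$. By \eqref{ops}, $\dif=\mathcal T\cdot\cR$, where
\[
\mathcal Tf=-\dif\cR f+R^{-2}h\int_0^1(Jf)(\cdot+\theta h)\,d\theta .
\]
The operator $\mathcal T$ is of weak type $(1,1)$ and is bounded on $L^p$ for $1<p<\infty$, uniformly in $h$. For $i\ge0$ let $\psi_i=\chi(2^{-i-2}|u|/K)$. Then
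\[
\psi_i\dif\Pi=\mathcal T\cdot(\psi_iE)+\mathcal T\cdot[\cR,\psi_i]\Pi-\Pi(\cdot+h)\dif\psi_i .
\]
The last two terms have $L^q$ norm at most $CLR/K$. Splitting $E$ at height $\la$, we find
\[
|\{|u|\le2^iK,\ |\dif\Pi|>\la\}|\le C\int_{\{|u|\le2^{i+1}K\}}\min\{|E/\la|^m,|E/\la|\}+C\Big(\frac{LR}{K\la}\Big)^q .
\]
Multiply by $2^{-i(1-1/N)}$ and sum over $i$. This gives $\om\{|\dif\Pi|>\la\}\le C_2B+C(LR/K\la)^q$, with $C_2$ independent of \eqref{H}.

By \eqref{same}, $|\dif P_\La|\le|\dif\Pi|$ unless $x$ or $x+h$ lies in $\{\Gamma>0\}$. By \eqref{Gam} and \eqref{w2}, this exceptional set has $\om$-measure at most $CL^{-q'}+C(R/K)^q$. Together with \eqref{B}, this gives
\[
\om\{|\dif P_\La|>\la\}\le C_1C_2\cS(\la)+\ell\La^{-\ka^2}\cW(R,\la).
\]
Set $C_0=C_1C_2$. This choice fixes the constants in \eqref{H}, and hence $\ell$. Then take $\La_*$ so large that $\ell\le\La^{\ka^2/2}$ and $\La^\ka\ge8$ for $\La\ge\La_*$. This proves \eqref{D} and completes the proof of Proposition \ref{cut}.\qed

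\section{A corrector for the high values of the pressure}\label{s5}
For a level $\La$ put $b_\La=\chi(f_\La/\La-\frac14)(P_{4\La}-P_\La)$. Then
\begin{equation}\label{b}
0\le b_\La\le3\La1_{\cN_\La},\qquad\tn{b_\La}\le\ell\La^{1-1/N},\qquad b^L:=\sum_{\La\ge L}b_\La=\pi-P_L\ \text{ on }\mathcal G_L .
\end{equation}

Fix a small $\delta>0$. Let $\varpi$ be a smooth probability density on the linear maps $\mathsf M$ of $\R^{d\times d}_{\rm sym}$, supported in $\{|\mathsf M|\le\delta\}$. Define
\[
\tilde F(\bD)=\int\big(F(\bD+\mathsf M\bD)-1\big)_+\varpi(\mathsf M)\,d\mathsf M .
\]
This function is convex and vanishes near $0$. For $\bD\ne0$ the map $\mathsf M\mapsto\mathsf M\bD$ is onto, so derivatives can be moved onto $\varpi$. Hence $\tilde F$ is smooth, and
\begin{equation}\label{Ft}
\begin{gathered}
|\nabla\tilde F|\le C|\bD|^{q-1},\qquad|\nabla^2\tilde F|\le C_\delta|\bD|^{q-2},\qquad|\tilde F-F|\le C\delta|\bD|^q+C,\\
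\tilde F\ge\mu|\bD_0|^q-C\delta|\bD|^q-C\min\{1,|\bD|^q\}.
\end{gathered}
\end{equation}
From now on, only constants marked with $\delta$ depend on it.

\begin{Proposition}\label{cor}
Let $L$ be a large level and $\cU=\{|u|\le L^{3\ka}\}$. There are an admissible field $z$ and fields $\bG,\cF\in\bigcap_{p<\infty}L^p_{\rm loc}$ such that
\begin{equation}\label{coreq}
\Div\big(\nabla\tilde F(\bD z)-b^L\bI\big)=\Div\bG+\cF,\qquad
\|\nabla z\|_{L^q(\cU)}\le C,\qquad\|\bG\|_{L^{q'}(\cU)}\le C\delta .
\end{equation}
As $L\to\infty$, uniformly in $\ep$ and $k$, we have $\tn z+\|\cF\|_{L^1(\cU)}\to0$, and $(|\nabla z|+|\bG|)1_\cU\to0$ in measure.
\end{Proposition}

\subsection{Separation of the levels}
Fix an integer $M\ge\delta^{-q'}$. A small $\alpha=\alpha(\delta)>0$ will be chosen below. Cut $[L,\infty)$ into intervals at the points $L^{(1+\alpha/M)^i}$, $i\ge0$. For some residue class of $i$ modulo $M$, the levels in the corresponding intervals satisfy $\sum c_\La\le C/M$. The sum of their $b_\La$ has norm at most $C\delta$ in $L^{q'}(\cU)$. It vanishes on $\cU$ outside a set of measure $CL^{-q'}$. We put this sum into $\bG$.

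The remaining levels lie in blocks $[\La_j^-,\La_j^+)$ with
\begin{equation}\label{gap}
\La_j^+\le(\La_j^-)^{1+2\alpha},\qquad\La_{j+1}^-\ge(\La_j^+)^{1+\alpha/M}.
\end{equation}
Only finitely many blocks contribute to $b^L$. Call a quantity attached to a block \emph{negligible} if it is at most $C_\delta(\La_j^-)^{-c_\delta}$, with $c_\delta>0$. Sums of negligible quantities over the blocks tend to zero as $L\to\infty$.

Fix a block, and write $\La=\La^-$. Let $b$ be the sum of the $b_{\La'}$ in the block. Put $R=\La^{1-q'+\ka}$ and $R'=R\La^\ka$. Let $w$ be the spatial convolution of $\om_\La$ with the probability density proportional to $e^{-|x|/R'}$. Then $|\nabla\log w|\le1/R'$, while our kernels decay exponentially at the smaller scale $R$. Commuting powers of $w$ with the operators gives three facts.
\begin{itemize}
\item $R\nabla H_R$ and $J_R/R$ are bounded on $L^p(w)$ for $1\le p<\infty$.
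\item $\cR_R$ is bounded on $L^p(w)$ for $1<p<\infty$.
\item For the pairing of $L^q(w)$ with $L^{q'}(w)$, $\cR_R$ is skew-symmetric up to an operator of norm $C\La^{-\ka}$.
\end{itemize}
By \eqref{w1}, there is $c_0>0$ such that, for every set $\mathcal A$,
\begin{equation}\label{bad}
w(\mathcal A)\le C\om_\La(\mathcal A)+C\La^{-q'-q\ka},\qquad|\mathcal B|\le C\La^{-q'-q\ka},\quad\mathcal B:=\cU\cap\{w<c_0\}.
\end{equation}

Fix $\varsigma>0$ with $(1-\varsigma)\min\{q,q'\}>1$. Call a field $X$ \emph{localized} if, for both signs,
\[
\int w|X|^{q'(1\pm\varsigma)}\le C_\delta(\La^\pm)^{\pm q'\varsigma}.
\]
For such a field and $\Upsilon\ge1$,
\begin{equation}\label{loc}
\int w|X|^{q'}1_{\{|X|\notin[\La^-/\Upsilon,\,\Upsilon\La^+]\}}\le C_\delta\Upsilon^{-q'\varsigma}.
\end{equation}
For small $\alpha$, \eqref{b} and \eqref{bad} show that $b$ is localized and that $\|b\|_{1,w}\le C\La^{1-q'}$. They also show that $\|b\|_{q',w}^{q'}\le C\sum c_{\La'}$ up to a negligible error, the sum being over the block. Set
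\[
\mathfrak b=\|b\|_{q',w}+1/\log\La .
\]
For large $L$, the sum of $\mathfrak b^{q'}$ over all blocks is at most $C$. Negligible quantities are small compared with any fixed power of $\mathfrak b$.

\subsection{Gradient descent in one block}
We do not solve the elliptic problem exactly, because we need to control $D_tz$. We take a bounded number of explicit steps instead.

Let $\beta$ be a cut-off function with $\beta=1$ on $[\La^{1-\alpha},\La^{1+3\alpha}]$, supported in $[\frac12\La^{1-\alpha},2\La^{1+3\alpha}]$, and with $|\tau\beta'(\tau)|\le C$. The maps
\[
\Xi_1(\bD)=\beta(|\bD|^{q-1})\nabla\tilde F(\bD),\qquad\Xi_2(E)=\beta(|E|)|E|^{q'-2}E
\]
have Lipschitz constants at most $C_\delta\La^{2-q'+C\alpha}$ and $C\La^{q'-2+C\alpha}$, respectively. For $\theta\in(0,1)$ define $z^0=0$ and
\[
Y^i=\Xi_1(\bD z^i)-b\bI,\qquad E^i=J_R\Div Y^i,\qquad z^{i+1}=z^i+\theta J_R\Xi_2(E^i).
\]
We shall use only $i\le i_0(\delta)$. By induction, $Y^i$, $E^i$ and $|\nabla z^i|^{q-1}$ are localized. By \eqref{loc}, the factors $\beta$ cause only negligible errors.

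Consider $I(z)=\int w\,(\tilde F(\bD z)-b\Div z)$. Apply Korn's inequality to $w^{1/q}z^i$. The resulting error $\|z^i\|_{q,w}/R'$ is negligible. With \eqref{Ft} and \eqref{loc} we get
\[
I(z^i)\ge c\|\nabla z^i\|_{q,w}^q-C\mathfrak b^{q'} .
\]
So, as long as $I(z^i)\le0$, we have $\|\nabla z^i\|^q_{q,w}+\|E^i\|^{q'}_{q',w}\le C\mathfrak b^{q'}$. Taylor's formula, \eqref{Ft} and the approximate skew-symmetry of $\cR_R$ then give
\[
I(z^{i+1})\le I(z^i)-\theta\|E^i\|_{q',w}^{q'}+C_\delta\theta^{\min\{q,2\}}\mathfrak b^{q'}+\text{negligible},
\]
where $C_\delta$ comes from \eqref{Ft} only. Fix $\theta$ so that the third term is at most $\theta(\delta\mathfrak b)^{q'}/4$. While $\|E^i\|_{q',w}>\delta\mathfrak b$, each step lowers $I$ by at least $\theta(\delta\mathfrak b)^{q'}/2$. Since $I\ge-C\mathfrak b^{q'}$, some $i\le i_0:=C/(\theta\delta^{q'})$ satisfies
\begin{equation}\label{stop}
\|\nabla z^i\|_{q,w}^q\le C\mathfrak b^{q'},\qquad\|E^i\|_{q',w}\le\delta\mathfrak b .
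\end{equation}
The number $i_0$ does not depend on $\alpha$. We drop the index $i$. By \eqref{ops},
\begin{equation}\label{res}
\Div Y=-\Div\nabla J_RE+\Div H_RY .
\end{equation}

We now choose $\alpha$ so small that the following three quantities are negligible. First, Lemma \ref{slow}, \eqref{b} and the Lipschitz bounds give $\tn Y\le C_\delta\La^{1-1/N+Ci_0\alpha}$, and so
\[
\tn z\le C_\delta R\La^{q'-1-1/N+Ci_0\alpha}=C_\delta\La^{-11\ka+Ci_0\alpha}.
\]
Second, $\|Y\|_{1,w}\le C\La^{1-q'+C\alpha}$ and $|Y|\le C\La^{1+3\alpha}$. With \eqref{bad}, this gives
\[
\|\Div H_RY\|_{L^1(\cU)}\le C\La^{-\ka+C\alpha}.
\]
Third, let $X$ be $|\nabla z|^{q-1}$ or $\nabla J_RE$. The fields $Y$ and $\Xi_2(E^i)$ are bounded in $L^N$ and in $L^\infty$ as above. So $\|X\|_p\le C_{\delta,p}\La^{1+Ci_0\alpha}$ for all large $p<\infty$. For a fixed large $p$, H\"older's inequality and \eqref{bad} show that $\|X\|_{L^{q'}(\mathcal B)}$ is negligible.

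\subsection{Summation over the blocks}
Restore the index $j$ of the block, and let $X_j$ be either of the two fields just considered. Put $\Upsilon_j=(\La_j^-)^{\alpha/4M}$ and
\[
O_j'=(\cU\setminus\mathcal B_j)\cap\{\La_j^-/\Upsilon_j\le|X_j|\le\Upsilon_j\La_j^+\},\qquad O_j=O_j'\setminus\bigcup_{i>j}O_i' .
\]
Then $|O_j'|\le C(\Upsilon_j/\La_j^-)^{q'}$. The norm of $X_j$ in $L^{q'}(O'_j\setminus O_j)$ is at most $C\Upsilon_j\La_j^+\sum_{i>j}\Upsilon_i/\La_i^-$, which is negligible by \eqref{gap}. Together with \eqref{loc}, this shows that $\|X_j\|_{L^{q'}(\cU\setminus O_j)}$ is negligible. The sets $O_j$ are disjoint, and their total measure tends to zero.

Let $z=\sum z_j$. Up to errors that tend to zero in $L^q(\cU)$ and $L^{q'}(\cU)$ respectively, the sums $\sum\nabla z_j$ and $\sum\nabla JE_j$ have disjointly supported terms. By \eqref{stop}, their norms are at most $C$ and $C\delta$. Both tend to zero in measure. The map $\nabla\tilde F$ vanishes at $0$ and is uniformly continuous from bounded subsets of $L^q$ to $L^{q'}$. Therefore
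\[
\nabla\tilde F(\bD z)-\sum_j\Xi_{1,j}(\bD z_j)\to0\quad\text{in }L^{q'}(\cU).
\]
Put this difference into $\bG$ and sum \eqref{res} over $j$. This proves Proposition \ref{cor}.\qed

\section{Existence of weak solutions}\label{s6}
We use the following compactness statement twice.

\begin{Proposition}\label{comp}
Let $(\vr_n,u_n,\bS_n)$ solve \eqref{app} with $\ep_n\to0$, and with either $k_n\equiv k$ or $k_n\to\infty$. Suppose that $\vr_n(0)$ converges in $L^\gamma$ and $(\sqrt{\vr_n}u_n)(0)$ converges in $L^2$. Suppose also that $\vr_n^\gamma$ is equi-integrable on compact subsets of $Q$. Then, along a subsequence, $\vr_n\to\vr$ in $L^\gamma_{\rm loc}(Q)$, and the weak limits $u,\bS$ satisfy \eqref{law} a.e.\ in $Q$.
\end{Proposition}

\subsection{Weak limits}
We pass to subsequences without comment. By \eqref{unif} and the equations, $\vr_n$ converges in $C_{\rm w}([0,T];L^\gamma)$ and $\vr_nu_n$ converges in $C_{\rm w}([0,T];L^a)$. The sink does not affect equicontinuity in time, because $\sigma\vr$ is bounded in $L^qL^1$ and $\sigma\vr|u|^2$ is bounded in $L^1$. By \eqref{exp}, both convergences are strong in $C([0,T];W^{-1,q'})$. Moreover $u_n,v_n\rightharpoonup u$ in $L^qW_0^{1,q}$. Hence
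\begin{equation}\label{conv}
\vr_nu_n,\ \vr_nv_n\to\vr u,\quad\vr_nu_n\otimes v_n\to\vr u\otimes u\quad\text{in }\cD',\qquad\int\vr_n|u_n|^2\to\int\vr|u|^2 .
\end{equation}
It follows that $\int\vr_n|u_n-V|^2\to\int\vr|u-V|^2$ for smooth $V$. Letting $V\to u$ in $L^2(\vr\,dx\,dt)$, we get $\int\vr_n\min\{|u_n-u|,1\}\to0$. The last factor is bounded in $L^qW_0^{1,q}$, so we may replace $\vr_n$ by $\vr$. Thus
\begin{equation}\label{um}
u_n\to u\quad\text{in measure on }\{\vr>0\}.
\end{equation}

Let $\av\cdot$ denote integration against the Young measure of $(u_n,\nabla u_n,\bS_n,[\vr_n^\gamma])$, with variables $(\mathsf u,\mathsf G,\mathsf S,\mathsf p)$. By equi-integrability, $\bar p=\av{\mathsf p}$ is also the weak limit of $\vr_n^\gamma$, and $\mathsf p=0$ on $\{\vr=0\}$. By Jensen's inequality,
\begin{equation}\label{mono}
\av{\mathsf S:\mathsf G}=\av{F(\mathsf G_{\rm sym})+F^*(\mathsf S)}\ge F(\bD u)+F^*(\bS)\ge\bS:\bD u .
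\end{equation}
For local statements we fix a cylinder $Q'=I'\times\Omega'\Subset Q$, and choose $\varphi=1$ near it.

\begin{Lemma}\label{var}
The function $\mathfrak v=\av{|\mathsf p-\bar p|^{q'}}^{1/q'}$ belongs to $L^{q'}(Q')$.
\end{Lemma}

\begin{proof}
By \eqref{D}, for levels $\La\ge\max\{\la,\La_*\}$,
\[
|\{|\dif\pi_n|>\la\}|\le2C_0\cS_n(\la)+2\La^{-\ka^2/2}\cW(|h|,\la)+C\La^{-3\ka q}+C\La^{-1}.
\]
Average over $|h|<R$. Let $n\to\infty$, then $R\to0$, then $\La\to\infty$. For $\beta\in C_c^1([0,\infty))$, the spatial averages of $\beta(\pi_n)$ over balls of radius $R$ converge strongly, by Lemma \ref{pres} and the Aubin--Lions lemma. So in this limit $\pi_n(x)$ and $\pi_n(x+h)$ become independent copies $\mathsf p,\mathsf p'$. We obtain
\[
\int_{Q'}\operatorname{Prob}\{|\mathsf p-\mathsf p'|>\la\}\le2C_0\liminf_n\cS_n(\la).
\]
Integrate against $\la^{q'-1}d\la$, and use Fatou's lemma and Jensen's inequality.
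\end{proof}

\subsection{The local energy defect}
Define
\[
\cD=\av{(\mathsf S-\mathsf p\bI):(\mathsf G-\nabla u)},\qquad\mathcal J=\av{\mathsf S(\mathsf u-u)} .
\]
By Lemma \ref{var}, $\cD\in L^1_{\rm loc}(Q)$.

\begin{Lemma}\label{key}
For a.e.\ $t$ and all $0\le\vartheta\in C_c^\infty(\Omega)$,
\begin{equation}\label{DJ}
\int_\Omega(\vartheta\cD+\mathcal J\cdot\nabla\vartheta)\,dx\le0 .
\end{equation}
\end{Lemma}

\begin{proof}
By separability, it is enough to treat one $\vartheta\in C_c^\infty(\Omega';[0,1])$ and $t\in I'$.

\emph{Step 1: parameters.} Fix a small $\delta$ and let $\eta_1=4^{1/\delta}/\delta$. By \eqref{tn} and \eqref{H}, there is a level $\La_0$ with $\La_0^{3\ka}\ge2\eta_1$ such that $\zeta_n=\zeta_{\La_0}$ satisfies
\begin{equation}\label{zs}
\tn{1-\zeta_n}+\|\nabla\zeta_n\|_{L^q(\{|u_n|\le2\eta_1\})}\le\delta\eta_1^{-2}.
\end{equation}
For each fixed level, $\nabla f_\La$ is bounded in $L^\infty$ and $D_tf_\La$ is bounded in $L^r$. Together with \eqref{tn}, this shows that $\zeta_n$ converges in measure on $Q$ to some $\bar\zeta$.

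By \eqref{piG} and \eqref{H}, the restriction of $\pi_n$ to $\mathcal G_{\La_0}\cap\{|u_n|\le2\eta_1\}$ is bounded in $L^{q'}$. The decomposition lemma \cite{FMP} says that, along a subsequence, truncating a bounded sequence in $L^{q'}$ at heights that diverge slowly enough makes its $q'$-th powers equi-integrable. Choose such heights $L_n\to\infty$ among the levels. Let $z_n,\bG_n,\cF_n$ be given by Proposition \ref{cor} with $L=L_n$.

Among the numbers $4^i/\delta$ with $0\le i\le1/\delta$ there is one, $\eta$, such that along a subsequence
\begin{equation}\label{trans}
\int_{\mathcal A_n}(|\nabla u_n|^q+|\nabla z_n|^q)\le C\delta,\qquad\mathcal A_n=\{\eta\le|(u_n,z_n)|\le2\eta\}.
\end{equation}

\emph{Step 2: the test function.} Let $V=V(x)$ be smooth, with $|V|\le2\eta$. Set
\[
\chi^\eta=\chi\Big(\frac{|(u,z)|}{4\eta}\Big),\qquad e(u,z,V)=\tfrac12\chi^\eta|u-z-V|^2,\qquad\Phi=\partial_ue .
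\]
We omit $n$ in this step. We have $|\Phi|\le C\eta$ and
\[
|\nabla\Phi-\chi^\eta\nabla(u-z-V)|\le C1_{\mathcal A}(|\nabla u|+|\nabla z|+|\nabla V|).
\]
Let $0\le\psi\in C_c^\infty(I')$. Use \eqref{chain} with the multiplier $\psi\vartheta\zeta$, and drop the term containing $\sigma$, which has a sign. On the support of $\zeta$ we have $\pi=P_L+b^L$. We eliminate $b^L$ by testing \eqref{coreq} with $\psi\vartheta\zeta\Phi$, which vanishes outside $\cU$. This gives
\begin{multline}\label{rel}
\int\psi\,\big(\bS-\nabla\tilde F(\bD z)+\bG-P_L\bI\big):\nabla(\vartheta\zeta\Phi)\\
\le\int\vr\,\big(eD_t(\psi\vartheta\zeta)+\psi\vartheta\zeta\,\partial_Ve\cdot(v\cdot\nabla)V\big)+o(1).
\end{multline}
The term $o(1)$ accounts for $\cF$ and $\vr D_tz$. The role of the corrector is the inequality
\begin{equation}\label{sign}
\big(\bS-\nabla\tilde F(\bD z)\big):\bD(u-z)\ge(F-\tilde F)(\bD u)-(F-\tilde F)(\bD z),
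\end{equation}
which follows from the convexity of $F$ and $\tilde F$.

Let $\mathfrak e_n$ be a large constant times the restriction to $Q'\cap\{|u|\le2\eta_1\}$ of
\begin{multline*}
(\delta+1_{\mathcal A})(|\nabla u|^q+|\nabla z|^q)+|\bG|(|\nabla u|+|\nabla z|)\\
+\eta_1(|\bS|+|\nabla z|^{q-1}+|\bG|)|\nabla\zeta|+\eta_1^2\vr|D_t\zeta| .
\end{multline*}
It does not depend on $V$. By \eqref{coreq}, \eqref{zs} and \eqref{trans}, the functions $\int_\Omega\mathfrak e_n\,dx$ converge weakly-$*$ to a measure $\mathfrak e$ on $[0,T]$ of mass at most $C\delta$.

\emph{Step 3: the limit $n\to\infty$.} The last two terms of $\mathfrak e_n$ bound all terms of \eqref{rel} that contain a derivative of $\zeta$, except $\psi\vartheta P_L\nabla\zeta\cdot\Phi$. The sequence $P_L\nabla\zeta\,1_{\{|u_n|\le2\eta_1\}}$ is equi-integrable, and tends to zero in $L^1$ on $\{\vr=0\}$. Call its weak limit $\mathfrak a$. By \eqref{um}, the exceptional term converges to $\int\psi\vartheta\,\mathfrak a\cdot\Phi(u,0,V)$.

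Let $\mathcal I_n$ be the integrand on the left of \eqref{rel} without the terms containing $\nabla\zeta$. The terms of $\mathcal I_n$ containing $P_L$, $\nabla V$ or $\nabla\vartheta$ are equi-integrable. By \eqref{sign} and \eqref{Ft}, the sum of the others is at least $-\psi\mathfrak e_n-C\psi$. So the negative part of $\mathcal I_n+\psi\mathfrak e_n$ is equi-integrable. Hence the lower limit of its integral is at least the Young measure limit of $\mathcal I_n$. In that limit $z$, $\nabla z$ and $\bG$ vanish, and $P_L$ becomes $\mathsf p$.

The remaining terms on the right of \eqref{rel} converge by \eqref{um} and \eqref{unif}. We obtain
\begin{equation}\label{lim}
\int_{I'}\psi\,\mathcal L(t,V)\,dt\le\int_{I'}\psi'\,\mathcal K(t,V)\,dt+2\int_{I'}\psi\,d\mathfrak e ,
\end{equation}
where $\mathcal K=\int_\Omega\vartheta\bar\zeta\vr e\,dx\ge0$ and
\begin{align*}
\mathcal L={}&\int_\Omega\bar\zeta\,\big\langle(\mathsf S-\mathsf p\bI):\big(\vartheta\,\partial_u\Phi\,\mathsf G+\vartheta\,\partial_V\Phi\,\nabla V+\Phi\otimes\nabla\vartheta\big)\big\rangle dx\\
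&-\int_\Omega\Big(\vartheta\,\mathfrak a\cdot\Phi+\bar\zeta\vr\big(e\,u\cdot\nabla\vartheta+\vartheta\,\partial_Ve\cdot(u\cdot\nabla)V\big)\Big)dx .
\end{align*}
The arguments of $e$ and $\Phi$ are $(\mathsf u,0,V)$ inside the angle brackets, and $(u,0,V)$ elsewhere.

\emph{Step 4: freezing the velocity.} The integrands of $\mathcal K$ and $\mathcal L$ are polynomials in $V$ and are affine in $\nabla V$. Their coefficients lie in $L^1(Q')$. The coefficients of the terms containing $\nabla V$ lie in $L^{q'}(Q')$. So \eqref{lim} extends to all $V\in W^{1,q}$ with $|V|\le2\eta$, and to Lipschitz $\psi$.

Let $t$ be a Lebesgue point of all these coefficients, viewed as functions of time with values in $L^1$ or $L^{q'}$. Suppose also that $\mathfrak e$ has a derivative $\mathfrak e'(t)$ and that $u(t)\in W^{1,q}$. Let $V_t$ be the pointwise projection of $u(t)$ onto the ball of radius $2\eta$. Then $e$, $\Phi$ and $\partial_Ve$ vanish at $(u(t),0,V_t)$. In particular, $\mathcal K(t,V_t)=0$ and the second line of $\mathcal L(t,V_t)$ vanishes.

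Take $\psi$ piecewise linear, equal to $1$ at $t$ and supported in $[t-h',t+h]$. Let $h'\to0$ and use $\mathcal K\ge0$. Then divide by $h$ and let $h\to0$. This gives $\mathcal L(t,V_t)\le4\mathfrak e'(t)$, and so
\[
\int_{I'}\mathcal L(t,V_t)_+\,dt\le C\delta .
\]
On $\{\vr>0\}$ we have $\mathsf u=u$, so the integrand of $\mathcal L(t,V_t)$ equals $\bar\zeta\vartheta\chi^\eta\cD$. On $\{\vr=0\}$ we have $\mathsf p=0$, and the integrand is dominated by the integrable function $C\av{|\mathsf S|(|\mathsf G|+|\nabla u|+|\mathsf u|+|u|)}$. As $\delta\to0$, we have $\eta\to\infty$ and $\bar\zeta\to1$ in measure. Dominated convergence gives \eqref{DJ}.
\end{proof}

Let $\mathfrak d=\av{|\mathsf u-u|^q}^{1/q}$, extended by zero. Apply Minkowski's inequality to the joint Young measure of $u_n-u$ and its translate. This gives
\[
\|\dif\mathfrak d\|_q\le\sup_n\|\dif(u_n-u)\|_q\le C|h|.
\]
Thus $\mathfrak d\in L^q(0,T;W_0^{1,q})$. Also $\mathfrak d=0$ on $\{\vr>0\}$, and
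\begin{equation}\label{Jb}
|\mathcal J|\le\av{|\mathsf S|^{q'}}^{1/q'}\mathfrak d .
\end{equation}
A function in $W^{1,q}$ is differentiable in the $L^q$ sense a.e., and its gradient vanishes a.e.\ on its zero set. So for a.e.\ $(t,x)\in\{\vr>0\}$, the mean of $\mathfrak d^q(t)$ over $B_R(x)$ is $o(R^q)$. Let $\vartheta$ concentrate at $x$ in \eqref{DJ}. We get $\cD\le0$ a.e.\ on $\{\vr>0\}$. Since $\mathsf p=0$ in the vacuum, \eqref{mono} yields
\begin{equation}\label{flux}
\av{\mathsf p\tr\mathsf G}\ge\bar p\Div u\quad\text{a.e.\ in }Q .
\end{equation}

\subsection{Strong convergence of the density}
Let $\beta_i(\vr)$ equal $\vr^\gamma$ for $\vr\le i$, and continue it by its tangent line. Then $\vr\beta_i'-\beta_i=(\gamma-1)p_i$, where $p_i=\min\{\vr,i\}^\gamma$. Denote by $B_i$, $C_i$ and $\Sigma$ the weak limits of $\beta_i(\vr_n)$, $p_i(\vr_n)\Div v_n$ and $\sigma_n\vr_n$. If $k_n\to\infty$, then $\Sigma=0$ and all terms containing it are to be omitted. As in \eqref{conv},
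\[
\partial_t\vr+\Div(\vr u)=-\Sigma,\qquad\partial_tB_i+\Div(B_iu)=-(\gamma-1)C_i-\beta_i'(k)\Sigma .
\]
By equi-integrability, $B_i\uparrow\bar p$.

Since the mollifier is even, $C_i$ is also the weak limit of $[p_i(\vr_n)]\Div u_n$. We have $0\le[p_i(\vr_n)]\le[\vr_n^\gamma]$, and the weak limit of the difference decreases to zero as $i\to\infty$. Adjoin $[p_i(\vr_n)]$ to the Young measure and truncate $\mathsf G$. We find that, almost everywhere,
\begin{equation}\label{Ci}
C_i\to\av{\mathsf p\tr\mathsf G},\qquad|C_i|\le\av{\mathsf p|\tr\mathsf G|}\le C(\bar p+\mathfrak v)\av{|\mathsf G|^q}^{1/q}.
\end{equation}

The right side of \eqref{Ci} need not be integrable, so we localize. Let $\mathfrak l=\av{\log(1+\mathsf p)}$. By Lemma \ref{pres}, $\tn{\log(1+\pi_n)}\le C$. Passing to the limit in conservative form gives $\mathfrak l\in L^N(Q')$ and $(\partial_t+u\cdot\nabla)\mathfrak l\in L^r(Q')$. On $\{\mathfrak l\le j\}$ we have $\mathsf p\le e^{2j}$ with probability at least $\frac12$. Hence $\bar p\le e^{2j}+2\mathfrak v$ there. By Lemma \ref{var}, the right side of \eqref{Ci} is integrable on $Q'\cap\{\mathfrak l\le j\}$.

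Since $B_i\in L^\gamma\subset L^{q'}$, its equation can be renormalized \cite{DL}. For $\tau>0$, the function $Z_i=(B_i+\tau)^{1/\gamma}$ satisfies
\[
\partial_tZ_i+\Div(Z_iu)=\frac1\gamma Z_i^{1-\gamma}\Big((\gamma-1)(B_i\Div u-C_i)+\gamma\tau\Div u-\beta_i'(k)\Sigma\Big).
\]
Multiply by $\chi(\mathfrak l/j)$. The commutator lemma of \cite{DL} justifies the product rule, because $Z_i$ is bounded in $L^\gamma\subset L^{r'}$. The additional term is $O(1/j)$ in $L^1(Q')$. Let $i\to\infty$, using \eqref{Ci} and \eqref{flux}. Then let $j\to\infty$ and $\tau\to0$. When $k$ is finite, $\beta_i'(k)=\gamma k^{\gamma-1}$ for $i\ge k$, and $\bar p\le k^\gamma$. We obtain
\[
\partial_t\bar p^{1/\gamma}+\Div(\bar p^{1/\gamma}u)\le-\Sigma\quad\text{in }\cD'(Q).
\]

Thus $Z=\bar p^{1/\gamma}-\vr$, which is nonnegative by convexity, satisfies $\partial_tZ+\Div(Zu)\le0$. We have $Z\in L^{q'}(Q)$ and, by Hardy's inequality, $u/\dist(x,\partial\Omega)\in L^q(Q)$. So $\int_\Omega Z\,dx$ is nonincreasing.

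Let $(\vr_0,\mathbf m_0)$ be the limit of the initial data. By \eqref{en}, for a.e.\ $t$,
\[
\mathcal E(\vr,\vr u)(t)+\frac1{\gamma-1}\int_\Omega(\bar p-\vr^\gamma)(t)\,dx\le\mathcal E(\vr_0,\mathbf m_0).
\]
The pair $(\vr,\vr u)$ is weakly continuous, and $\mathcal E$ is weakly lower semicontinuous. So the integral tends to zero as $t\to0$ outside a null set. Since $Z^\gamma\le\bar p-\vr^\gamma$, we conclude that $Z=0$. By strict convexity and equi-integrability, $\vr_n\to\vr$ in $L^\gamma_{\rm loc}(Q)$.

\subsection{Identification of the stress}
Now $\mathsf p=\vr^\gamma$. Hence $\cD=\av{\mathsf S:\mathsf G}-\bS:\bD u$, which is nonnegative by \eqref{mono}. By \eqref{Jb} and Hardy's inequality, $\mathcal J/\dist(x,\partial\Omega)\in L^1(Q)$. We may therefore let $\vartheta\uparrow1$ in \eqref{DJ}, and we get $\int_Q\cD\le0$. So equality holds throughout \eqref{mono}, which is \eqref{law}. This proves Proposition \ref{comp}.\qed

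\subsection{Proof of Theorem \ref{main}}
For $k\in\mathbb N$ choose smooth data with $0<\vr_0^k\le k$, such that
\[
\vr_0^k\to\vr_0\ \text{ in }L^\gamma,\qquad(\vr^k_0)^{1/2}u_0^k\to\mathbf m_0/\sqrt{\vr_0}\ \text{ in }L^2 .
\]
For fixed $k$ the densities are bounded, so Proposition \ref{comp} applies as $\ep\to0$. Hence there is $\ep_k\le1/k$ such that the corresponding solution satisfies
\[
\|\vr_k^\gamma-[\vr_k^\gamma]\|_1\le1/k .
\]
By Lemma \ref{pres}, $[\vr_k^\gamma]$ is bounded in $L^{1+1/N}_{\rm loc}(Q)$. So $\vr_k^\gamma$ is equi-integrable on compact sets, and Proposition \ref{comp} applies again as $k\to\infty$. It gives \eqref{law}, and $[\vr_k^\gamma]\to\vr^\gamma$ in $L^1_{\rm loc}(Q)$.

By \eqref{unif}, the sinks $\sigma\vr$ and $\sigma\vr u$ tend to zero in $L^1$. With \eqref{conv} we obtain \eqref{ce}, \eqref{me} and the initial conditions. The continuity equation holds in the renormalized sense by \cite{DL}, since $\gamma>q'$. Finally, the energy inequality follows from \eqref{en}, from \eqref{law}, and from the weak lower semicontinuity of $\mathcal E$, $\int F$ and $\int F^*$. Thus $(\vr,u,\bS)$ satisfies Definition \ref{def}.\qed

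\end{document}
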